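\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ext}{ext}
\newcommand{\Pos}{\mathsf P}
\newcommand{\Prob}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\theenumi}{\roman{enumi}}

\title{Quantum insertion processes and sinkless orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

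\begin{abstract}
An orientation of a graph of maximum degree $\Delta\geq 3$ is sinkless if every vertex of degree $\Delta$ has an outgoing edge. For fixed $\Delta$, classical randomized distributed algorithms need $\Theta(\log\log n)$ rounds to find one. For quantum algorithms the best lower bound has been $2^{\Omega(\log^* n)}$, due to Brandt and G\"ottlicher. We prove that quantum algorithms also need $\Omega(\log\log n)$ rounds, even on trees and with messages of unrestricted size. The same bound holds for the distributed Lov\'asz local lemma, for $\Delta$-coloring and for $(2\Delta-2)$-edge coloring. The proof encodes an algorithm by consistent matrix-valued weights on words. Complex interpolation turns a small probability of error into a small worst-case error, after which the letters can be deleted one at a time.
\end{abstract}

\maketitle

\section{Introduction}

In the {\bf quantum-LOCAL model} \cite{GKM}, each vertex of an $n$-vertex graph is a quantum computer. It initially knows $n$, its degree, a numbering of its edges, and a unique identifier in $\{1,\ldots,n\}$. In each {\bf round}, every vertex applies an arbitrary quantum operation to its registers and then sends one register along each of its edges. Registers have finite but unrestricted dimension. After $T$ rounds every vertex makes a measurement and announces an output. When edges are to be labeled, the two endpoints must announce the same label. The vertices share no entanglement at the start, but we allow them to share classical randomness.

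Fix $\Delta\geq 3$. An orientation of a graph of maximum degree $\Delta$ is {\bf sinkless} if every vertex of degree $\Delta$ has an outgoing edge. Finding one is the basic special case of the distributed Lov\'asz local lemma.

Two lower bounds underlie much of the classical theory on graphs of bounded degree. Linial \cite{Linial} showed that $(\Delta+1)$-coloring takes $\Omega(\log^* n)$ rounds. Brandt et al.\ \cite{BFH} showed that sinkless orientation and $\Delta$-coloring take $\Omega(\log\log n)$ rounds, by the method now called round elimination.

The first bound fails for quantum algorithms. An early indication was the discovery by Holroyd and Liggett \cite{HL} of finitely dependent colorings of $\mathbb Z$, built by an insertion algorithm, and their extension to other graphs in \cite{Akbari}. Flin, Li and Suomela \cite{FLS} have now shown that every locally checkable problem of classical complexity $O(\log^* n)$ can be solved with high probability in $O(1)$ quantum rounds.

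Whether the second bound survives has remained open. Round elimination is not valid for quantum algorithms in general \cite{Balliu}. Coiteux-Roy et al.\ \cite{CR24} proved quantum lower bounds for coloring trees with few colors by comparison with graphs of large girth and large chromatic number; by Brooks' theorem, this comparison cannot reach $\Delta$ colors. The closest earlier result is due to Brandt and G\"ottlicher \cite{BG}, who proved a lower bound of $2^{\Omega(\log^* n)}$ for sinkless orientation, in a model stronger than quantum-LOCAL. A form of round elimination for finitely dependent outputs gives $\Omega(\log^* n)$ for $3$-coloring rooted trees of unbounded degree \cite{FMZ}. Arguments that use quantum mechanics itself have been found for coloring cycles with probability one \cite{CR26}, and with four colors in a single one-way round \cite{GL}.

We show that the second bound does survive.

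\begin{thm}\label{thm:main}
Let $\Delta\geq3$, and suppose that $8\Delta^{6T+8}\leq\ln n$. Consider a $T$-round quantum-LOCAL algorithm for one of the following problems:
\begin{enumerate}
\item sinkless orientation;
\item proper vertex coloring with $\Delta$ colors;
\item proper edge coloring with $2\Delta-2$ colors.
\end{enumerate}
Then there is an $n$-vertex tree of maximum degree $\Delta$, with a choice of identifiers and edge numberings, on which the algorithm succeeds with probability at most $2\exp(-n^{1/8})$. In particular, each problem requires $\Omega(\log_\Delta\log n)$ rounds.
\end{thm}

For fixed $\Delta$, there are classical $O(\log\log n)$-round algorithms for sinkless orientation \cite{GS}, and for $\Delta$-coloring trees when $\Delta\geq55$ \cite{CKP}. The quantum complexity of these problems is therefore $\Theta(\log\log n)$.

An instance of the {\bf distributed local lemma} consists of $n$ events determined by independent variables. Each event has probability at most $p$ and shares variables with at most $\Delta$ others. The events are the vertices, and they are adjacent when they share a variable. They must agree on values of the variables for which no event occurs.

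\begin{cor}\label{cor:LLL}
For every fixed $\Delta\geq3$, a quantum-LOCAL algorithm that solves the distributed local lemma with probability at least $1/2$ needs $\Omega(\log\log n)$ rounds, even if it is promised that $p\leq2^{-\Delta}$.
\end{cor}

Both results come from a statement about infinite trees. Let $\bT$ be a tree with bipartition $V_0\cup V_1$, and let $A=A_+\sqcup A_-$ be a finite alphabet. In a {\bf protocol of length $L$}, the two classes take turns. At each time $t=1,\ldots,L$, every vertex of $V_{t\bmod 2}$ performs a quantum operation and sends a letter, possibly in superposition, along each of its edges. The last letters are classical. They direct an edge away from the sender if the letter is in $A_+$, and toward the sender otherwise. A {\bf sink} is a vertex with no outgoing edge. A protocol is {\bf invariant} under a group $\Gamma$ of class-preserving automorphisms if $v$ and $gv$ behave alike for all $g\in\Gamma$. Precise definitions are in Section~\ref{sec:weighted}.

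\begin{thm}\label{thm:invariant}
Let $\bT$ be an infinite tree with all degrees at most $D$, where $D\geq3$. Suppose that a $\Gamma$-invariant protocol of length $L\geq1$ satisfies
\[
\sup_v\Prob(v\text{ is a sink})<\exp\bigl(-D^{3L+5}\bigr).
\]
Then $\bT$ has a deterministic $\Gamma$-invariant orientation with no sink.
\end{thm}

It is essential that the threshold does not depend on the size of the alphabet.

Our setup resembles Levy's study of insertion processes \cite{Levy}. There a process is encoded by weights $B(x)$ of words, which obey a recursion over the last inserted letter and a consistency identity $\sum_aB(xa)=C_nB(x)$. The idea is that these identities are rigid enough to force combinatorial structure on the underlying graph, and so to rule processes out. Protocols have a similar encoding, although we use no theorem of \cite{Levy}. Each step of a protocol inserts a letter at the end of the word carried by an edge. The weights are positive semidefinite matrices indexed by words, and consistency expresses the conservation of probability.

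One further ingredient is needed. A classical proof may discard unlikely words, since this cannot increase the probability of an error. In a quantum protocol, unlikely words may cancel an error by interference, so we keep them and change the way in which weights are measured. For each vertex $\rho$ we construct a family of norms on the edges, in which all vertex weights are bounded by one and the error at $\rho$ is small in the worst case. This family differs from a fixed one only near $\rho$. A geometric mean over $\rho$ then makes all errors small at once. With worst-case bounds in hand, we run a backward induction modeled on \cite{BFH}.

\subsection*{Open questions}

Our proof uses that the initial state is a product state, once the shared randomness is fixed.

\begin{question}
Does Theorem~\ref{thm:main} hold if the vertices share an entangled state that is prepared before the graph is chosen?
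\end{question}

The output of a protocol is finitely dependent, but we use more than this.

\begin{question}
How small can the probability of a sink be, as a function of $k$, in an automorphism-invariant $k$-dependent orientation of the $3$-regular tree?
\end{question}

Our induction follows one convex set on each edge. Round elimination for other problems would have to follow several, together with their sums and intersections.

\begin{question}
Can maximal matching be solved with high probability in $f(\Delta)$ quantum rounds, for some $f(\Delta)=o(\Delta)$ that does not depend on $n$?
\end{question}

\subsection*{Overview}
Section~\ref{sec:weighted} defines the weights of a protocol. Section~\ref{sec:means} constructs the geometric mean and does not refer to protocols. Theorem~\ref{thm:invariant} is proved in Section~\ref{sec:orient}. Theorem~\ref{thm:main} and Corollary~\ref{cor:LLL} are deduced from it in Section~\ref{sec:finite}.

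\section{Matrix-Weighted Insertion}\label{sec:weighted}

In this section we attach weights to a protocol and express the probability of a sink in terms of them. In quantum information theory these weights are known as strategies \cite{GW} or combs \cite{CDP}.

For a finite set $W$, let $\Pos(W)$ be the cone of positive semidefinite complex matrices indexed by $W$. We write $X\leq Y$ if $Y-X\in\Pos(W)$. We use the bilinear pairing
\[
\ip XY:=\sum_{w,w'}X(w,w')Y(w,w')=\tr(XY^{\mathsf T}).
\]
It is real and non-degenerate on Hermitian matrices, and $\Pos(W)$ is its own dual cone. For matrices $x,y$ with rows indexed by $W$,
\begin{equation}\label{eq:HS}
\ip{xx^*}{yy^*}=\|x^{\mathsf T}y\|_2^2,
\end{equation}
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. A matrix $B\in\Pos(W_1\times\cdots\times W_k)$ defines a multilinear form
\[
B[X_1,\ldots,X_k]:=\ip B{X_1\otimes\cdots\otimes X_k}.
\]
On positive semidefinite arguments this form is non-negative and increasing in each variable. For non-empty compact sets $\cS_i\subset\Pos(W_i)$, we write $B[\cS_1,\ldots,\cS_k]$ for its maximum over $X_i\in\cS_i$.

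A {\bf word} of length $t$ is an element of $A^t$. Inserting a last letter takes $X\in\Pos(A^{t-1})$ to $X\otimes I\in\Pos(A^t)$. Deleting the last letter takes $Y\in\Pos(A^t)$ to $\widehat Y\in\Pos(A^{t-1})$, where
\[
\widehat Y(w,w'):=\sum_{a\in A}Y(wa,w'a).
\]
These operations are adjoint:
\begin{equation}\label{eq:adjoint}
\ip{X\otimes I}Y=\ip X{\widehat Y}.
\end{equation}

\subsection{Consistency}

At time $t$ the vertices of $V_{t\bmod2}$ are the {\bf senders} and the others are the {\bf receivers}. We use these terms also for $t=0$, when nothing is sent. Let $v$ be a vertex of degree $k$. It has a memory Hilbert space $H_{v,t}$ at time $t$, with $H_{v,0}=\bC$. If $v$ sends at time $t\geq1$, it applies an isometry
\[
J_{v,t}\colon H_{v,t-1}\to H_{v,t}\otimes(\bC^A)^{\otimes k}
\]
and passes one factor $\bC^A$ to each neighbor. If $v$ receives, then $H_{v,t}=H_{v,t-1}\otimes(\bC^A)^{\otimes k}$. Any quantum operation can be put in this form by keeping its environment in memory.

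Let $w$ be a $k$-tuple of words of length $t$, one for each edge at $v$. For $a\in A^k$, let $wa$ be obtained by appending one letter to each word. Define vectors $\psi_v(w)\in H_{v,t}$ by $\psi_v(\emptyset)=1$ and the following recursion, in which $w$ has length $t-1$:
\begin{align*}
J_{v,t}\,\psi_v(w)&=\sum_{a}\psi_v(wa)\otimes|a\rangle&&\text{if $v$ sends at time $t$},\\
\psi_v(wa)&=\psi_v(w)\otimes|a\rangle&&\text{if $v$ receives at time $t$}.
\end{align*}

\begin{dfn}
The {\bf weight} of $v$ at time $t$ is the Gram matrix $B_{v,t}\in\Pos\bigl((A^t)^k\bigr)$ given by
\[
B_{v,t}(w,w'):=\psi_v(w')^*\psi_v(w).
\]
The protocol is $\Gamma$-invariant if, for all $g\in\Gamma$, all $v$ and all $t$, relabeling the edges by $g$ takes $B_{v,t}$ to $B_{gv,t}$.
\end{dfn}

The arguments of the form $B_{v,t}[\,\cdot\,]$ are indexed by the neighbors $u$ of $v$, and we write $B_{v,t}[(X_u)_u]$. The following is our version of the consistency identity.

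\begin{lemma}\label{lem:consistent}
Let $1\leq t\leq L$. Then
\begin{align}
B_{v,t}[(X_u\otimes I)_u]&=B_{v,t-1}[(X_u)_u]&&\text{if $v$ sends at time $t$},\label{eq:send}\\
B_{v,t}[(Y_u)_u]&=B_{v,t-1}[(\widehat Y_u)_u]&&\text{if $v$ receives at time $t$}.\label{eq:receive}
\end{align}
\end{lemma}
\begin{proof}
For a sender, $\sum_aB_{v,t}(wa,w'a)=B_{v,t-1}(w,w')$ because $J_{v,t}$ is an isometry. For a receiver, $B_{v,t}=B_{v,t-1}\otimes I$.
\end{proof}

To say that the last letters are classical means that their sender keeps a copy of them. Thus for every vertex $v$, sender or receiver,
\begin{equation}\label{eq:classical}
B_{v,L}(wa,w'a')=0\qquad\text{whenever }a\neq a'.
\end{equation}
Let $\Pi_v\in\Pos(A^L)$ be the diagonal projection onto the words whose last letter directs an edge toward $v$. Then $\Pi_u+\Pi_v=I$ for adjacent $u$ and $v$. Define the {\bf sink weight}
\[
S_v:=\Pi_v^{\otimes k}B_{v,L}\Pi_v^{\otimes k},\qquad\text{so that}\qquad S_v[(X_u)_u]=B_{v,L}[(\Pi_vX_u\Pi_v)_u].
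\]
By \eqref{eq:classical}, the matrix $B_{v,L}$ commutes with $\Pi_v^{\otimes k}$. Hence
\begin{equation}\label{eq:SleB}
0\leq S_v\leq B_{v,L}.
\end{equation}

\subsection{Branch weights}

For adjacent vertices $u$ and $v$ we define $P_{uv,t}\in\Pos(A^t)$, the weight that the branch containing $u$ presents to $v$. Set $P_{uv,0}=1$. If $u$ receives at time $t\geq1$, set
\begin{equation}\label{eq:Preceive}
P_{uv,t}:=P_{uv,t-1}\otimes I.
\end{equation}
If $u$ sends at time $t\geq1$, define $P_{uv,t}$ by requiring that for all $X$,
\begin{equation}\label{eq:branch}
\ip{P_{uv,t}}X=B_{u,t}\bigl[X,(P_{xu,t})_{x\neq v}\bigr].
\end{equation}
Here $X$ is the argument indexed by $v$, and $x$ runs over the other neighbors of $u$. These are receivers, so the right side is already defined.

\begin{lemma}\label{lem:branch}
The branch weights have the following properties.
\begin{enumerate}
\item If $u$ sends at time $t\geq1$, then $\widehat P_{uv,t}=P_{uv,t-1}$.
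\item Equation \eqref{eq:branch} holds for all adjacent $u,v$ and all $t$.
\item $B_{v,t}[(P_{uv,t})_u]=1$ for all $v$ and $t$.
\item $\Prob(v\text{ is a sink})=S_v[(P_{uv,L})_u]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (i)--(iii) by induction on $t$, the case $t=0$ being trivial. If $u$ sends, put $X\otimes I$ in \eqref{eq:branch}. Then \eqref{eq:adjoint}, \eqref{eq:Preceive}, \eqref{eq:send} and (ii) at time $t-1$ give (i). If $u$ receives, then \eqref{eq:receive}, (i) and (ii) at time $t-1$ show that the right side of \eqref{eq:branch} equals $\ip{P_{uv,t-1}}{\widehat X}=\ip{P_{uv,t}}X$. This proves (ii). The same identities show that the left side of (iii) takes the same value at times $t-1$ and $t$.

For (iv), first suppose that the tree is finite. By induction on $t$, the joint state of the memories at time $t$ is $\sum_w\bigotimes_x\psi_x(w|_x)$. Here $w$ assigns a word of length $t$ to every edge, and $w|_x$ is its restriction to the edges at $x$. The last letters lie in the memories of their receivers, so measuring them restricts the range of this sum. Taking the squared norm,
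\[
\Prob(v\text{ is a sink})=\sum_{w,w'}\prod_xB_{x,L}(w|_x,w'|_x),
\]
where $w$ and $w'$ range over the assignments that make $v$ a sink. Summing from the leaves toward $v$ by means of (ii) gives (iv).

On an infinite tree, both sides of (iv) depend only on the operations performed within distance $L$ of $v$. We may therefore cut the tree at distance $L+1$ and let the new leaves send a fixed letter.
\end{proof}

\section{Geometric Means of Corners}\label{sec:means}

We will measure weights by means of convex sets of matrices, which serve as unit balls. In this section we construct a mean of such sets that commutes with duality and respects multilinear bounds. The ingredients are known, and we indicate their sources as they appear. We give proofs because we need this particular combination of properties.

\subsection{Corners}

A {\bf corner} is a compact convex set $\cC\subset\Pos(W)$ that contains a positive definite matrix, and such that $0\leq X\leq X'\in\cC$ implies $X\in\cC$. See \cite{BTW} for a general study of such sets. For a non-empty compact set $\cS\subset\Pos(W)$, put
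\begin{align*}
\cS^{\downarrow}&:=\{X\in\Pos(W)\colon X\leq X'\text{ for some }X'\in\cS\},\\
\cS^\circ&:=\{Y\in\Pos(W)\colon\ip XY\leq1\text{ for all }X\in\cS\}.
\end{align*}
We call $\cS^\circ$ the {\bf polar} of $\cS$. The polar of a corner is a corner.

\begin{lemma}\label{lem:bipolar}
If $\cS\subset\Pos(W)$ is non-empty, compact and convex, then a matrix $X\in\Pos(W)$ lies in $\cS^\downarrow$ if and only if $\ip XY\leq1$ for all $Y\in\cS^\circ$. In particular, $\cC^{\circ\circ}=\cC$ for every corner $\cC$.
\end{lemma}
\begin{proof}
One direction is clear. If $X\notin\cS^\downarrow$, then $X$ lies outside the closed convex set $\cS-\Pos(W)$, which contains $0$. Hence there is a Hermitian $Y$ with $\ip XY>1$ and with $\ip{X'-Z}Y\leq1$ for all $X'\in\cS$ and $Z\in\Pos(W)$. The latter condition forces $Y\geq0$ and $Y\in\cS^\circ$.
\end{proof}

Let $\delta(\cC,\cC')$ be the least $r\geq0$ such that $\cC\subset e^r\cC'$ and $\cC'\subset e^r\cC$. This is a metric on corners. Taking polars is an isometry, and $B[\cC_1,\ldots,\cC_k]$ is a continuous function of the corners.

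The metric is complete. Indeed, corners are the sets $\{g\leq1\}$, where $g$ is a continuous, increasing, sublinear function on $\Pos(W)$ that vanishes only at $0$. In these terms $\delta$ is the uniform distance between the functions $\log g$ on $\Pos(W)\setminus\{0\}$, and the listed properties of $g$ pass to limits.

\subsection{The mean of two corners}

The next construction is Calder\'on's complex interpolation \cite{Calderon}. The use of matrix factorization to identify an interpolation space goes back at least to Kouba \cite{Kouba}. All integrals are over the unit circle with its uniform probability measure. We use two classical theorems.

\begin{itemize}
\item {\bf Matrix factorization} (Wiener and Masani \cite{WM}). Let $X(z)$ be a measurable matrix function on the circle with $cI\leq X(z)\leq c^{-1}I$ for some $c>0$. Then $X=FF^*$ almost everywhere, where $F$ and $F^{-1}$ are bounded analytic matrix functions on the disc.
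\item {\bf Minimax} (Fan \cite{Fan}). Let $f(X,G)$ be concave and continuous in $X$ on a compact convex set, and convex in $G$ on a convex set. Then $\inf_G\max_Xf=\max_X\inf_Gf$.
\end{itemize}

\begin{lemma}\label{lem:midpoint}
To any two corners $\cC,\cC'\subset\Pos(W)$ one can assign a corner $M_2(\cC,\cC')=M_2(\cC',\cC)$ in such a way that
\begin{equation}\label{eq:midpolar}
M_2(\cC,\cC')^\circ=M_2\bigl(\cC^\circ,(\cC')^\circ\bigr),
\end{equation}
and that for all positive semidefinite $B$ and all corners $\cC_i,\cC_i'\subset\Pos(W_i)$,
\begin{equation}\label{eq:midineq}
B\bigl[(M_2(\cC_i,\cC'_i))_i\bigr]\leq B[(\cC_i)_i]^{1/2}\,B[(\cC'_i)_i]^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\cC(z)=\cC$ on the upper half of the circle and $\cC(z)=\cC'$ on the lower half. Consider the bounded analytic matrix functions $F$ on the disc, with rows indexed by $W$ and any finite number of columns, such that $F(z)F(z)^*\in\cC(z)$ almost everywhere on the circle. Let $\cS$ be the closure of the set of all matrices $F(0)F(0)^*$, and define $M_2(\cC,\cC'):=\cS^\downarrow$.

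The set $\cS$ is bounded by the maximum principle. It is convex, because we may place $\sqrt p\,F$ and $\sqrt{1-p}\,F'$ side by side. Constant functions show that it contains $\cC\cap\cC'$, so it contains a positive definite matrix $X_0\in\cC\cap\cC'$. Thus $M_2(\cC,\cC')$ is a corner. Replacing $F(z)$ by $F(-z)$ shows that $M_2$ is symmetric.

To prove \eqref{eq:midineq}, write $B=bb^*$, and let $F_i$ be a function as above for the pair $(\cC_i,\cC_i')$. By \eqref{eq:HS} we have $B[(F_iF_i^*)_i]=\|h\|_2^2$, where $h=b^{\mathsf T}(F_1\otimes\cdots\otimes F_k)$. Since $h$ is bounded and analytic,
\[
\log\|h(0)\|_2^2\leq\int\log\|h\|_2^2\leq\tfrac12\log B[(\cC_i)_i]+\tfrac12\log B[(\cC_i')_i].
\]
Continuity and monotonicity of the form now give \eqref{eq:midineq}.

The pairing $\ip XY$ is itself of the form $B[X,Y]$, with $B=\omega\omega^*$ and $\omega=\sum_w|w\rangle\otimes|w\rangle$. Hence \eqref{eq:midineq} gives the inclusion $\supset$ in \eqref{eq:midpolar}.

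For the other inclusion, let $Y=yy^*\in M_2(\cC,\cC')^\circ$ and fix $\eta\in(0,1)$. Let $X$ range over the measurable matrix functions with $X(z)\in\cC(z)$ almost everywhere. These form a weakly compact convex subset of $L^2$. Let $G$ range over the bounded analytic matrix functions with $G(0)=y$. The function
\[
f(X,G):=\int\ip{X(z)}{G(z)G(z)^*}
\]
is linear and weakly continuous in $X$, and convex in $G$.

Given $X$, factor $(1-\eta)X+\eta X_0=FF^*$ by the Wiener--Masani theorem. Then $F(0)F(0)^*\in M_2(\cC,\cC')$. Take $G=(F^{\mathsf T})^{-1}F(0)^{\mathsf T}y$. By \eqref{eq:HS},
\[
(1-\eta)f(X,G)\leq\int\|F^{\mathsf T}G\|_2^2=\ip{F(0)F(0)^*}Y\leq1.
\]
As $\eta$ was arbitrary, $\inf_Gf(X,G)\leq1$ for every $X$. By the minimax theorem there is a single $G$ with $\max_Xf(X,G)\leq1+\eta$. We can maximize separately at each $z$, so the bounded function
\[
p(z):=\max_{X'\in\cC(z)}\ip{X'}{G(z)G(z)^*}
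\]
has integral at most $1+\eta$.

Let $\varphi$ be a scalar outer function with $|\varphi|^2=p+\eta$ on the circle. Jensen's inequality gives
\[
|\varphi(0)|^2=\exp\int\log(p+\eta)\leq1+2\eta.
\]
The function $G/\varphi$ is bounded and analytic, and $(G/\varphi)(G/\varphi)^*\in\cC(z)^\circ$ almost everywhere. Therefore $M_2(\cC^\circ,(\cC')^\circ)$ contains $Y/|\varphi(0)|^2$, and hence also $Y/(1+2\eta)$. Let $\eta\to0$.
\end{proof}

\subsection{Symmetric means}

One could interpolate $N$ corners by dividing the circle into $N$ arcs, but the result might depend on their order. To preserve invariance under $\Gamma$ we need a symmetric mean. We obtain one by the iteration of Es-Sahib and Heinich \cite{EH}, which was used for matrices by Ando, Li and Mathias \cite{ALM}.

\begin{prop}\label{prop:mean}
For each $N\geq2$ and each finite set $W$, there is a symmetric map $M_N$ from $N$-tuples of corners in $\Pos(W)$ to corners in $\Pos(W)$, such that the following hold.
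\begin{enumerate}
\item $M_N(\cC^1,\ldots,\cC^N)^\circ=M_N\bigl((\cC^1)^\circ,\ldots,(\cC^N)^\circ\bigr)$.
\item If $B$ is positive semidefinite and $\cC_i=M_N(\cC_i^1,\ldots,\cC_i^N)$ for $1\leq i\leq k$, then
\[
B[\cC_1,\ldots,\cC_k]\leq\prod_{j=1}^NB[\cC_1^j,\ldots,\cC_k^j]^{1/N}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
We first record two consequences of (i) and (ii). Applying (ii) to the pairing, and using (i) and Lemma~\ref{lem:bipolar}, we get
\begin{equation}\label{eq:lipschitz}
\delta\bigl(M_N(\cC^1,\ldots,\cC^N),M_N(\cD^1,\ldots,\cD^N)\bigr)\leq\frac1N\sum_j\delta(\cC^j,\cD^j).
\end{equation}
Applying (ii) with $k=1$ and $B\in\cC^\circ$ gives $M_N(\cC,\ldots,\cC)\subset\cC$. The same holds for $\cC^\circ$, so by (i) we have $M_N(\cC,\ldots,\cC)=\cC$.

Now use induction on $N$, starting from Lemma~\ref{lem:midpoint}. For $N\geq3$, consider the operation on $N$-tuples that replaces every entry by the mean $M_{N-1}$ of the other entries. By the preceding paragraph and the symmetry of $M_{N-1}$, it moves each entry by at most the diameter of the tuple, and it divides the diameter by at least $N-1\geq2$. Under iteration all entries therefore converge to a common limit. Let $M_N$ be this limit.

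The operation commutes with permutations and with polars, so $M_N$ is symmetric and satisfies (i). By (ii) for $M_{N-1}$, applying the operation to each of the $k$ tuples does not increase $\prod_jB[\cC_1^j,\ldots,\cC_k^j]$. This product converges to $B[\cC_1,\ldots,\cC_k]^N$, which proves (ii).
\end{proof}

\section{Invariant Orientations}\label{sec:orient}

We prove Theorem~\ref{thm:invariant} in three steps.
\begin{enumerate}
\item Subsection~\ref{sub:root} constructs, for each vertex $\rho$, a family of corners on which the sink weight of $\rho$ is small.
\item Subsection~\ref{sub:average} averages these families. The result is an invariant family on which every sink weight is small.
\item Subsection~\ref{sub:delete} deletes the letters one at a time. When only the empty word remains, the matrices are numbers, and their sizes orient the edges.
\end{enumerate}

Fix a protocol as in the theorem. We may assume that every $P_{uv,t}$ is positive definite. To arrange this, let each vertex independently abandon the protocol with a small probability $\gamma$. A vertex that does so sends uniformly random letters and keeps a copy of them. Its weight becomes $(1-\gamma)B_{v,t}$ plus a positive multiple of the identity, so the branch weights become positive definite by \eqref{eq:Preceive} and \eqref{eq:branch}. Invariance and \eqref{eq:classical} are preserved. A ball of radius $L$ has at most
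\[
N:=D^{L+1}
\]
vertices, so each sink probability changes by at most $N\gamma$. For small $\gamma$, all sink probabilities are thus still at most
\[
\varepsilon:=\exp\bigl(-D^{3L+5}\bigr).
\]

\subsection{Corners attached to a root}\label{sub:root}

\begin{dfn}\label{dfn:admissible}
Consider corners $\cC_{uv,t}\subset\Pos(A^t)$, indexed by ordered pairs of adjacent vertices and by $0\leq t\leq L$. They form an {\bf admissible family} if
\begin{enumerate}
\item $\cC_{vu,t}=\cC_{uv,t}^\circ$;
\item $X\otimes I\in\cC_{uv,t}$ whenever $X\in\cC_{uv,t-1}$ and $v$ sends at time $t$;
\item $B_{v,t}[(\cC_{uv,t})_u]\leq1$ for all $v$ and $t$.
\end{enumerate}
\end{dfn}

One may think of $\cC_{uv,t}$ as the set of weights that $u$ is allowed to present to $v$. By \eqref{eq:adjoint} and Lemma~\ref{lem:bipolar}, in the presence of (i), condition (ii) is equivalent to
\begin{equation}\label{eq:nest}
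\ip{X\otimes I}Y=\ip X{\widehat Y}\leq1\qquad\text{for all }X\in\cC_{uv,t-1},\ Y\in\cC_{vu,t}.
\end{equation}
It is therefore also equivalent to requiring that $\widehat Y\in\cC_{vu,t-1}$ for all $Y\in\cC_{vu,t}$.

For a corner $\cC\subset\Pos(A^{t-1})$, define a corner in $\Pos(A^t)$ by
\[
\ext_{v,t}\cC:=\begin{cases}
\{X\otimes I\colon X\in\cC\}^\downarrow&\text{if $v$ sends at time $t$},\\
\{Y\in\Pos(A^t)\colon\widehat Y\in\cC\}&\text{if $v$ receives at time $t$}.
\end{cases}
\]
If $u$ and $v$ are adjacent, then \eqref{eq:adjoint} and Lemma~\ref{lem:bipolar} give
\begin{equation}\label{eq:extpolar}
(\ext_{v,t}\cC)^\circ=\ext_{u,t}(\cC^\circ).
\end{equation}
Also, by Lemma~\ref{lem:consistent},
\begin{equation}\label{eq:extbound}
B_{v,t}[(\ext_{v,t}\cC_u)_u]\leq B_{v,t-1}[(\cC_u)_u].
\end{equation}

For $0\leq s\leq L$ we define corners that describe a branch which follows the protocol until time $s$ and is unconstrained afterwards:
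\[
\cA^s_{uv,t}:=\begin{cases}
\{P_{uv,t}\}^\downarrow&\text{if }t\leq s,\\
\ext_{v,t}\cA^s_{uv,t-1}&\text{if }t>s.
\end{cases}
\]
Since $\cA^0_{uv,0}=[0,1]$ is its own polar, \eqref{eq:extpolar} shows that
\begin{equation}\label{eq:zero}
(\cA^0_{uv,t})^\circ=\cA^0_{vu,t}.
\end{equation}

Fix a root $\rho$, and put $s(v):=\max\{L-\dist(v,\rho),0\}$. If $u$ is a child of $v$, set
\[
\cC^\rho_{uv,t}:=\cA^{s(v)}_{uv,t},\qquad\cC^\rho_{vu,t}:=\bigl(\cA^{s(v)}_{uv,t}\bigr)^\circ.
\]

\begin{lemma}\label{lem:root}
The family $\cC^\rho$ is admissible, and $S_\rho[(\cC^\rho_{u\rho,L})_u]\leq\varepsilon$. If adjacent vertices $u$ and $v$ are both at distance at least $L$ from $\rho$, then $\cC^\rho_{uv,t}=\cA^0_{uv,t}$.
\end{lemma}
\begin{proof}
The last assertion follows from \eqref{eq:zero}. Since $s(\rho)=L$, we have $\cC^\rho_{u\rho,t}=\{P_{u\rho,t}\}^\downarrow$ for all $t$. Lemma~\ref{lem:branch}(iv) then gives the bound on $S_\rho$, and Lemma~\ref{lem:branch}(iii) gives condition (iii) of Definition~\ref{dfn:admissible} at $\rho$. Condition (i) holds by construction.

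For condition (ii), suppose that $v$ sends at time $t$. For every $s$, insertion maps $\cA^s_{uv,t-1}$ into $\cA^s_{uv,t}$, and deletion maps $\cA^s_{vu,t}$ into $\cA^s_{vu,t-1}$. For $t>s$ these statements hold by definition. For $t\leq s$ they follow from \eqref{eq:Preceive} and Lemma~\ref{lem:branch}(i). The first gives (ii) when $u$ is a child of $v$, and the second gives it when $u$ is the parent of $v$.

It remains to check condition (iii) at a vertex $v\neq\rho$. Let $p$ be its parent, so that $s(p)\in\{s(v),s(v)+1\}$. We use induction on $t$.

Suppose first that $t\leq s(v)$, or that $t=s(v)+1=s(p)$ and $v$ sends at time $t$. Then $\cC^\rho_{uv,t}=\{P_{uv,t}\}^\downarrow$ for every child $u$; in the second case this uses \eqref{eq:Preceive}. Moreover $\cC^\rho_{pv,t}=\{P_{vp,t}\}^\circ$. For $X_u\in\cC^\rho_{uv,t}$, Lemma~\ref{lem:branch}(ii) now gives
\[
B_{v,t}[(X_u)_u]\leq B_{v,t}\bigl[X_p,(P_{uv,t})_{u\neq p}\bigr]=\ip{P_{vp,t}}{X_p}\leq1.
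\]

In all other cases we claim that $\cC^\rho_{uv,t}=\ext_{v,t}\cC^\rho_{uv,t-1}$ for every neighbor $u$. The bound then follows from \eqref{eq:extbound} and the inductive hypothesis. For a child $u$ the claim holds because $t>s(v)$. For $u=p$ it suffices, by \eqref{eq:extpolar}, to show that
\[
\cA^{s(p)}_{vp,t}=\ext_{p,t}\cA^{s(p)}_{vp,t-1}.
\]
If $t>s(p)$, this is the definition. Otherwise $t=s(p)$, and $v$ receives while $p$ sends. In that case it is \eqref{eq:Preceive}.
\end{proof}

\subsection{Averaging over the root}\label{sub:average}

\begin{prop}\label{prop:uniform}
There is an admissible family $\cC$ such that $\cC_{gu\,gv,t}=\cC_{uv,t}$ for all $g\in\Gamma$, and such that
\[
S_v[(\cC_{uv,L})_u]\leq\varepsilon^{1/N}\qquad\text{for every vertex }v.
\]
\end{prop}
\begin{proof}
Given adjacent $u$ and $v$, choose a set $R$ of exactly $N$ vertices that contains every vertex at distance less than $L$ from $\{u,v\}$. This is possible because all such vertices lie in the ball of radius $L$ around $v$. Define
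\[
\cC_{uv,t}:=M_N\bigl((\cC^\rho_{uv,t})_{\rho\in R}\bigr).
\]
By Lemma~\ref{lem:root}, all the more distant roots contribute the same corner $\cA^0_{uv,t}$. Since $M_N$ is symmetric, the result depends neither on $R$ nor on its ordering. The branch weights are $\Gamma$-invariant, so $\cC^{g\rho}_{gu\,gv,t}=\cC^\rho_{uv,t}$. It follows that $\cC$ is $\Gamma$-invariant.

Condition (i) of Definition~\ref{dfn:admissible} follows from Proposition~\ref{prop:mean}(i). The bilinear form in \eqref{eq:nest} is given by the positive semidefinite matrix $\sum_a\omega_a\omega_a^*$, where $\omega_a=\sum_w|w\rangle\otimes|wa\rangle$. Hence condition (ii) follows from Proposition~\ref{prop:mean}(ii).

Finally, fix $v$. For all the edges at $v$, use one set $R$ containing the ball of radius $L$ around $v$. Applying Proposition~\ref{prop:mean}(ii) to $B_{v,t}$ gives condition (iii). Applying it to $S_v$ gives
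\[
S_v[(\cC_{uv,L})_u]\leq\prod_{\rho\in R}S_v[(\cC^\rho_{uv,L})_u]^{1/N}.
\]
The factor with $\rho=v$ is at most $\varepsilon^{1/N}$ by Lemma~\ref{lem:root}. Every other factor is at most $1$, by \eqref{eq:SleB} and the admissibility of $\cC^\rho$.
\end{proof}

\subsection{Deleting letters}\label{sub:delete}

The next lemma is an approximate version of the fact that a subspace equals its double annihilator.

\begin{lemma}\label{lem:double}
Let $B\in\Pos(W_1\times\cdots\times W_k)$, and let $\cC_i\subset\Pos(W_i)$ be corners with $B[\cC_1,\ldots,\cC_k]\leq1$. Let $\cD_i\subset\Pos(W_i)$ be non-empty compact convex sets, and let $\lambda,\tau\in(0,1]$. Suppose that for each $i$ we have $X_i\in\cC_i$ and
\[
\ip{X_i}Y\leq\lambda\qquad\text{for all }Y\in\cC_i^\circ\cap\tau\cD_i^\circ.
\]
Then
\[
B[X_1,\ldots,X_k]\leq10^k\lambda+(2/\tau)^k\,B[\cD_1,\ldots,\cD_k].
\]
\end{lemma}
\begin{proof}
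The set $\cC_i^\circ\cap\tau\cD_i^\circ$ is the polar of the convex hull of $\cC_i\cup\tau^{-1}\cD_i$. Apply Lemma~\ref{lem:bipolar} to $X_i/\lambda$. Since $\lambda\leq1$, we obtain $X_i\leq Z_i+R_i$ for some $Z_i\in\tau^{-1}\cD_i$ and $R_i\in\lambda\cC_i$.

The matrix $Z_i$ may be large, so we replace it by a bounded one. By Douglas' factorization lemma \cite{Douglas}, the inequality $xx^*\leq yy^*$ implies $x=yc$ for a contraction $c$. Taking $y=\bigl(Z_i^{1/2}\ \ R_i^{1/2}\bigr)$, we can write
\[
X_i^{1/2}=z_i+r_i,\qquad z_iz_i^*\leq Z_i,\qquad r_ir_i^*\leq R_i.
\]
Put $U_i=z_iz_i^*$. Since $(x\pm y)(x\pm y)^*\leq2xx^*+2yy^*$, we have
\[
X_i\leq2U_i+2R_i\qquad\text{and}\qquad U_i\leq2X_i+2R_i.
\]
The second inequality shows that $U_i\in4\cC_i$. The first shows that
\[
B[X_1,\ldots,X_k]\leq2^kB[U_1+R_1,\ldots,U_k+R_k].
\]
Expand the form on the right. The term $B[U_1,\ldots,U_k]$ is at most $B[Z_1,\ldots,Z_k]\leq\tau^{-k}B[\cD_1,\ldots,\cD_k]$. The other terms sum to at most $\sum_{j\geq1}\binom kj\lambda^j4^{k-j}\leq5^k\lambda$.
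\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
Let $\cC$ be the family from Proposition~\ref{prop:uniform}. Set
\[
K:=2\cdot10^D,\qquad\tau_0:=20^{-D},\qquad\tau_{t+1}:=\tau_t^{D+2}.
\]
Since $\ln20\leq D$ and $D+2\leq D^2$, we have
\begin{equation}\label{eq:threshold}
\varepsilon^{1/N}=\exp\bigl(-D^{2L+4}\bigr)\leq20^{-D(D+2)^{L+1}}=\tau_{L+1}.
\end{equation}

For each $0\leq t\leq L$ and each edge, with sender $v$ and receiver $u$ at time $t$, we define two subsets $\cD_{uv,t}$ and $\cE_{vu,t}$ of $\Pos(A^t)$. The definition runs backward in time:
\begin{align*}
\cD_{uv,L}&:=\{\Pi_vX\Pi_v\colon X\in\cC_{uv,L}\},\\
\cE_{vu,t}&:=\cC_{vu,t}\cap\tau_t\,\cD_{uv,t}^\circ,\\
\cD_{vu,t-1}&:=\{\widehat Y\colon Y\in\cE_{vu,t}\}.
\end{align*}
The last line is consistent with our indexing, because $u$ is the sender at time $t-1$. All these sets are compact and convex and contain $0$, and the whole construction is $\Gamma$-invariant. Put
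\[
\alpha_t:=\sup_{v}B_{v,t}[(\cD_{uv,t})_u],\qquad\beta_t:=\sup_{u}B_{u,t}[(\cE_{vu,t})_v],
\]
where $v$ ranges over the senders and $u$ over the receivers at time $t$. We claim that
\begin{equation}\label{eq:induction}
\alpha_t\leq K\tau_{t+1}\quad\text{and}\quad\beta_t\leq K\tau_t\qquad\text{for }0\leq t\leq L.
\end{equation}

\emph{The case $t=L$.} Proposition~\ref{prop:uniform} and \eqref{eq:threshold} give $\alpha_L\leq\tau_{L+1}$. Now let $u$ be a receiver, and let $Y_v\in\cE_{vu,L}$ for each neighbor $v$. For every $X\in\cC_{uv,L}$ we have
\[
\ip X{\Pi_vY_v\Pi_v}=\ip{\Pi_vX\Pi_v}{Y_v}\leq\tau_L.
\]
Hence $\Pi_vY_v\Pi_v\in\tau_L\,\cC_{vu,L}$. By \eqref{eq:classical}, the matrix $B_{u,L}$ is a direct sum of positive semidefinite blocks, one for each tuple of last letters. Each tuple either makes $u$ a sink or directs an edge toward some neighbor $x$. Therefore
\begin{align*}
B_{u,L}[(Y_v)_v]&\leq S_u[(Y_v)_v]+\sum_xB_{u,L}\bigl[\Pi_xY_x\Pi_x,(Y_v)_{v\neq x}\bigr]\\
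&\leq\tau_{L+1}+D\tau_L\leq K\tau_L.
\end{align*}

\emph{From $t$ to $t-1$.} By \eqref{eq:receive} we have $\alpha_{t-1}=\beta_t\leq K\tau_t$. To bound $\beta_{t-1}$, let $v$ be a receiver at time $t-1$, and hence a sender at time $t$. Take $X_u\in\cE_{uv,t-1}$ for each neighbor $u$. Admissibility gives $X_u\otimes I\in\cC_{uv,t}$. If $Y$ lies in $\cE_{vu,t}=\cC_{uv,t}^\circ\cap\tau_t\cD_{uv,t}^\circ$, then $\widehat Y\in\cD_{vu,t-1}$, and so
\[
\ip{X_u\otimes I}Y=\ip{X_u}{\widehat Y}\leq\tau_{t-1}.
\]
Thus Lemma~\ref{lem:double} applies to $B_{v,t}$ and the matrices $X_u\otimes I$, with $\lambda=\tau_{t-1}$ and $\tau=\tau_t$. Combining it with \eqref{eq:send}, we get
\[
\beta_{t-1}\leq10^D\tau_{t-1}+(2/\tau_t)^D\alpha_t\leq10^D\tau_{t-1}+2^DK\tau_t^2.
\]
Since $2^DK\tau_t\leq2$ and $\tau_t\leq\tau_{t-1}$, this is at most $K\tau_{t-1}$. This proves \eqref{eq:induction}.

\emph{The orientation.} At time $0$ all matrices are numbers. We have $B_{v,0}=1$ and $\cC_{uv,0}=[0,1]$, the latter being a mean of copies of $[0,1]$. For adjacent $v\in V_0$ and $u\in V_1$, let $r_{uv}$ be the largest element of $\cD_{uv,0}$. Direct the edge from $v$ to $u$ if $r_{uv}\leq\tau_0$, and from $u$ to $v$ otherwise. This orientation is $\Gamma$-invariant.

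If some $v\in V_0$ were a sink, then
\[
\alpha_0\geq\prod_ur_{uv}>\tau_0^D>K\tau_1.
\]
If some $u\in V_1$ were a sink, then $1\in\cE_{vu,0}$ for each of its neighbors $v$, and so $\beta_0\geq1>K\tau_0$. Both conclusions contradict \eqref{eq:induction}.
\end{proof}

\section{Algorithms on Finite Trees}\label{sec:finite}

We now return to the quantum-LOCAL model. The reductions between the three problems are known. The use of an edge coloring to pass from vertex colorings to orientations appears in \cite{BFH}, and in descriptive combinatorics in \cite{Marks}. The reduction for edge colorings is from \cite{CHLPU}.

Let $\bT_\Delta$ be the $\Delta$-regular tree. An algorithm is {\bf anonymous} if it uses neither identifiers nor shared randomness. For problems (i) and (ii) of Theorem~\ref{thm:main}, number the edges at each vertex according to a fixed proper $\Delta$-edge coloring of $\bT_\Delta$. For problem (iii), number them uniformly at random, independently at each vertex.

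We say that there is an {\bf error near $o$} if the outputs of the vertices within distance $2$ of $o$ already violate the requirements of the problem. This includes the case in which the endpoints of an edge announce different labels for it.

\begin{lemma}\label{lem:local}
Run an anonymous $T$-round quantum algorithm for one of the three problems on $\bT_\Delta$. For every vertex $o$,
\[
\Prob(\text{error near }o)\geq\varepsilon_T:=\exp\bigl(-\Delta^{6T+8}\bigr).
\]
\end{lemma}
\begin{proof}
We apply Theorem~\ref{thm:invariant} with $D=\Delta$ and $L=2T+1$, for which $3L+5=6T+8$.

Consider problems (i) and (ii). After computing its output, let each vertex select one of its edges. For (i) it selects its lowest-numbered outgoing edge, or edge $1$ if it has none. For (ii), a vertex of color $i$ selects edge $i$. If both endpoints of an edge select it, then there is an error near each of them.

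Let $\bT$ be obtained from $\bT_\Delta$ by placing a new vertex in the middle of every edge. Let $V_1$ consist of the original vertices and $V_0$ of the midpoints. At time $2j-1$, the original vertices send their messages for round $j$ to the midpoints. At time $2j$, each midpoint passes each of its two messages to the other side. We pad all messages to a common alphabet. At time $L$, each original vertex sends a letter of $A_+$ along its selected edge, and letters of $A_-$ along the others. Then an original vertex is never a sink, and a midpoint is a sink exactly when its edge is selected twice.

This protocol is invariant under the group $\Gamma$ of automorphisms of $\bT_\Delta$ that preserve the edge coloring. For every edge of $\bT_\Delta$, some element of $\Gamma$ exchanges its endpoints. In a $\Gamma$-invariant orientation of $\bT$, a midpoint with one incoming edge is therefore a sink. If no midpoint has an incoming edge, then the original vertices are sinks. So every $\Gamma$-invariant orientation has a sink. Every orbit of midpoints contains a neighbor of $o$, and there are finitely many orbits. By Theorem~\ref{thm:invariant}, some edge at $o$ is selected twice with probability at least $\varepsilon_T$.

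For problem (iii), take $\bT=\bT_\Delta$ with its bipartition. Each vertex chooses its own random edge numbering. The vertices of $V_1$ send their messages for round $j$ at time $2j-1$. The vertices of $V_0$ send theirs at time $2j$, without yet using the messages that have just arrived. At time $L$, each vertex of $V_1$ directs an edge away from itself if it has given the edge one of the colors $1,\ldots,\Delta-1$, and toward itself otherwise. At a sink, all $\Delta$ edges have received colors from a set of size $\Delta-1$. So a sink at $o$, or at a neighbor of $o$, implies an error near $o$.

The weight of a vertex is an average over all numberings of its edges. Hence the protocol is invariant under the group $\Gamma$ of all class-preserving automorphisms. This group is transitive on edges, so in an invariant orientation one of the two classes consists of sinks. It is also transitive on each class. By Theorem~\ref{thm:invariant}, either $o$ or its neighbors are sinks with probability at least $\varepsilon_T$.
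\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By hypothesis $\varepsilon_T\geq n^{-1/8}$. Let $m=\lceil n^{1/4}\rceil$, and take $m$ disjoint copies of the ball of radius $T+3$ in $\bT_\Delta$. Each has $b\leq\Delta^{T+4}\leq\frac18\ln n$ vertices, so $mb\leq n$. Join the balls in a chain by edges between leaves, and attach a path to a further leaf, using each leaf at most once. With a path of the right length, this gives an $n$-vertex tree of maximum degree $\Delta$. At the non-leaf vertices of the balls, number the edges as in Lemma~\ref{lem:local}. Number them arbitrarily elsewhere.

Give the $mb$ vertices of the balls independent uniform identifiers from $\{1,\ldots,n\}$. Let $E$ be the event that they are distinct. Then
\[
1-\Prob(E)\leq\frac{(mb)^2}{2n}\leq\frac{(\ln n)^2}{32\sqrt n}\leq\frac12.
\]
On $E$, give the unused identifiers to the remaining vertices. Off $E$, give them arbitrary identifiers. The algorithm can be run in either case, since the operations of a vertex depend on no identifier but its own.

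Condition on the shared randomness. In each ball we now have an anonymous algorithm, whose first step is to draw an identifier. The outputs within distance $2$ of the center depend only on operations within distance $T+2$ of it, so they have the same law as on $\bT_\Delta$. For different balls these sets of operations involve disjoint registers, initially in a product state. Errors near the $m$ centers are therefore independent. By Lemma~\ref{lem:local}, the output is correct with probability at most
\[
(1-\varepsilon_T)^m\leq\exp\bigl(-n^{1/8}\bigr).
\]

This bound persists after averaging over the shared randomness. Conditioning on $E$ multiplies it by at most $2$. Hence, for some choice of distinct identifiers and of edge numberings, the success probability is at most $2\exp(-n^{1/8})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LLL}]
We use the reduction of \cite{BFH}. Given a tree of maximum degree $\Delta$, let the variables be independent uniform orientations of its edges. To a vertex of degree $\Delta$ assign the event that it is a sink, and to any other vertex assign the empty event. Regard each event as a function of the variables on the incident edges. Every event has probability at most $2^{-\Delta}$, and the graph of the instance is the tree itself. One round suffices to name the variables by the identifiers of their endpoints. An assignment that avoids all the events is a sinkless orientation, so Theorem~\ref{thm:main}(i) applies.
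\end{proof}

\end{document}
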